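\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Remark}{Remark}
\newtheorem{Assumption}{Assumption}
\newenvironment{Proof}[1][Proof]
 {\begin{trivlist}\item[]{\bf #1. }}
 {\hspace*{\fill}$\Box$\end{trivlist}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\bf Exact travelling kinks in discrete Klein--Gordon lattices\\ at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the discrete sine--Gordon (Frenkel--Kontorova) lattice has exact travelling kinks, free of oscillatory tails, for every value of the lattice step size $h$. They exist for every topological charge $Q\ge C(1+h^2)$, where $C$ is an absolute constant. We determine their limiting shape and show that their speed obeys the law $1-c^2\asymp Q^{-2/3}$ at fixed $h$. Among kinks of given total variation, both the range of $h$ and the speed are optimal up to constants. For each such charge, the kinks fill a connected set that joins the continuous limit to step sizes of order $\sqrt Q$. The results hold for general symmetric on-site potentials, and they give single kinks between adjacent wells in Peyrard--Remoissenet lattices with narrow wells. The proof combines a maximum principle, derived from the first integral of the differential advance-delay equation, with a degree argument of Borsuk--Ulam type.
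\end{abstract}

\section{Introduction}

A chain of particles, tied to their neighbours by linear springs and resting on a substrate with several ground states, is the simplest mechanical model of a crystal dislocation \cite{FK38}. Its motion is governed by the discrete Klein--Gordon equation
\begin{equation}\label{lattice}
\ddot u_n=\frac{u_{n+1}-2u_n+u_{n-1}}{h^2}-W'(u_n),\qquad n\in\Z,\quad t\in\R,
\end{equation}
where $h>0$ is the step size, $h^{-2}$ is the coupling constant, and $W$ is the on-site potential. The choice $W(s)=1-\cos s$ gives the discrete sine--Gordon, or Frenkel--Kontorova, lattice. We work with the following class of potentials.

\begin{Assumption}\label{A}
The potential $W$ belongs to $C^2(\R)$, and there are numbers $M\ge1$ and $b>1$ such that
\begin{itemize}
\item[(i)] $0\le W\le M$, $|W'|\le M$ and $|W''|\le M$ on $\R$, $W(0)=0$, and $W(s)\ge s^2/M$ for $|s|\le1$;
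\item[(ii)] $W(b-s)=W(s)$ for all $s\in\R$.
\end{itemize}
\end{Assumption}

Thus $0$ and $b$ are ground states, and there may be others between them. For the sine--Gordon lattice one can take $M=3$ and $b=2\pi Q$, where the integer $Q\ge1$ is the topological charge. A travelling wave $u_n(t)=\phi(\zeta)$, $\zeta=n-ct/h$, solves the differential advance-delay equation
\begin{equation}\label{AD}
c^2\phi''(\zeta)=\phi(\zeta+1)-2\phi(\zeta)+\phi(\zeta-1)-h^2W'(\phi(\zeta)).
\end{equation}
By a \emph{travelling kink} we mean a solution $\phi\in C^2(\R)$ of (\ref{AD}) with $c>0$ and
\begin{equation}\label{BC}
\lim_{\zeta\to-\infty}\phi(\zeta)=0,\qquad \lim_{\zeta\to+\infty}\phi(\zeta)=b.
\end{equation}
We write $\Var\phi=\int_\R|\phi'|\,d\zeta$ for its total variation.

The question we take up is whether the lattice has any travelling kinks. Whatever the speed, some linear wave about the ground state has the same phase velocity. A moving kink is therefore expected to radiate, and (\ref{BC}) can hold only at exceptional speeds.

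Numerical evidence for such speeds goes back to Peyrard and Kruskal \cite{PK84}. They found that a single sine--Gordon kink loses energy, while kinks of higher charge can move steadily even in a highly discrete lattice. Curves of these solutions on the plane $(c,h)$ were computed in \cite{SZE00,ACR03}, and in \cite{CK00} for a fourth-order approximation. Single kinks were found numerically for deformed potentials \cite{SZE00,ACR03}. Formal asymptotics beyond all orders for small $h$ were developed in \cite{OPB06,AMP14}.

Much less has been proved. Iooss and Pelinovsky \cite{IP06}, building on \cite{IK00}, reduced (\ref{AD}) near $(c,h)=(1,0)$ to a scalar fourth-order equation. Under two generic assumptions they showed that its connections between small periodic orbits persist in the lattice, and they left the persistence of true kinks open. For piecewise quadratic potentials and their small perturbations, fronts that connect wave trains in adjacent wells were constructed in \cite{KZ11,BSZ17,BSZ18}. Exact kinks are known when the nonlinearity is designed to fit a prescribed profile and step size \cite{FZK99}. For the sine potential there are fronts between \emph{maxima} of $W$ \cite{IJM13,S19}, a problem in which the resonance is avoided. We know of no published proof that the Frenkel--Kontorova lattice has a travelling kink between ground states, for any $h$, $c$ or $Q$.

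Our main conclusion is that \emph{travelling kinks exist for every step size $h$, as soon as $b\ge C_0(1+h^2)$}, where $C_0$ depends only on $M$. No generic or numerical assumption is made. We also find the shape and the speed of these kinks, show that a total variation of order $1+h^2$ is necessary, and obtain global branches on the plane $(c,h)$. The precise statements are Theorems \ref{T1}--\ref{T3} in Section 2.

The argument runs as follows. A kink of large height moves almost at the speed of sound. Its interior is nearly a free linear wave, and the substrate acts only at its two edges. The edges are fully nonlinear and fully discrete, and no limiting profile is available for them. We avoid the need for one in two ways. First, the first integral of (\ref{AD}) implies a maximum principle, which shows that \emph{every} possible edge delivers to the chain an impulse that is bounded above and below. Second, the edge problem has Fredholm index one, so a Borsuk--Ulam argument supplies solutions. The same degree argument adjusts the speed and the width so that the waves emitted by the two edges cancel.

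The paper is arranged in six sections. Section 2 treats the dispersion relation, gives a formal picture of the kinks, and states the theorems. Section 3 contains an exact decomposition of solutions, the index computation and the first integral. The a priori analysis is carried out in Section 4, and the theorems are proved in Section 5. Section 6 lists what remains open. Appendices A and B prove a weighted estimate and a topological lemma.

Throughout, $C$ and the constants implied in ${\rm O}(\cdot)$ and $\asymp$ depend only on $M$. In particular, they do not depend on $h$ or $b$.

\section{Dispersion relation and the shape of fast kinks}

Without the substrate, equation (\ref{AD}) has the dispersion function
$$
D(\Lambda)=2\cosh\Lambda-2-c^2\Lambda^2 .
$$
We parameterize the speeds $0<c<1$ by the wave number $\kappa\in(0,2\pi)$, where
\begin{equation}\label{kappa}
c=\frac2\kappa\sin\frac\kappa2 .
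\end{equation}
Then $D$ vanishes at $\Lambda=\pm i\kappa$ and has a double zero at $\Lambda=0$. As $\kappa\to0$, these roots merge into the quadruple zero studied in \cite{IP06}.

\begin{Lemma}\label{L-disp}
There are absolute constants $\nu,\kappa_0\in(0,1)$ such that the following holds for $0<\kappa\le\kappa_0$ in the strip $|\Re\Lambda|<\nu$.
\begin{itemize}
\item[(a)] $D(\Lambda)=\Lambda^2(\Lambda^2+\kappa^2)\,m(\Lambda)$, where $m$ is analytic, uniformly bounded, free of zeros, and positive on $i\R$.
\item[(b)] There are real numbers $\alpha,\beta$ and a real even Lipschitz function $K$ such that
\begin{equation}\label{partial}
\frac1{D(\Lambda)}=\frac{\alpha-\beta\Lambda^2}{\Lambda^2(\Lambda^2+\kappa^2)}+\int_\R K(x)e^{-\Lambda x}dx,
\qquad |K(x)|+|K'(x)|\le Ce^{-\nu|x|}.
\end{equation}
Moreover, $\alpha=\kappa^2/(1-c^2)\in[12,13]$, $|\beta|\le1$, and $\alpha_1:=\alpha+\beta\kappa^2\in[11,14]$.
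\end{itemize}
\end{Lemma}

\begin{Proof}
The function $S(\Lambda)=(2\cosh\Lambda-2)/\Lambda^2=1+\Lambda^2/12+\Lambda^4/360+\dots$ is entire in $\Lambda^2$, and $c^2=S(i\kappa)$. Hence
$$
m(\Lambda)=\frac{S(\Lambda)-S(i\kappa)}{\Lambda^2+\kappa^2}
$$
is entire in $(\Lambda^2,\kappa^2)$. For $\kappa=0$ it is positive on $i\R$, because $m(0)=1/12$ and $S(i\xi)<1$ for real $\xi\ne0$. For $|\Re\Lambda|\le1$ we have $m=-c^2\Lambda^{-2}+{\rm O}(|\Lambda|^{-4})$ at infinity, uniformly in small $\kappa$. By continuity, (a) holds on a closed strip $|\Re\Lambda|\le\nu$.

Let $\alpha-\beta\Lambda^2$ interpolate $1/m$ at $\Lambda^2=0$ and $\Lambda^2=-\kappa^2$. Then $\alpha=\kappa^2/(1-c^2)\ge12$, and $\alpha\to12$, $\beta\to2/5$ as $\kappa\to0$. The difference between $1/D$ and the rational term in (\ref{partial}) is a second divided difference of $1/m$ in the variable $\Lambda^2$. It is therefore even, analytic and uniformly bounded in the strip. Comparing expansions at infinity, we see that it equals
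$$
\frac{c^{-2}-\beta}{1-\Lambda^2}+{\rm O}\big((1+|\Lambda|)^{-4}\big).
$$
The first term is the transform of a multiple of $e^{-|x|}$. For the second, we invert the transform on the lines $\Re\Lambda=\pm\nu$ and obtain the bound on $K$ and $K'$.
\end{Proof}

The following formal picture is not used in the proofs, but it explains the results. Inside a kink of large height, a particle crosses the substrate so quickly that the force $W'(\phi)$ has almost no effect. The force thus reduces to an impulse $a$ at one edge of the kink and an impulse $-a$ at the other. By (\ref{partial}), an impulse at $\zeta=0$ produces the response $\phi'\approx12a\kappa^{-2}(1-\cos\kappa\zeta)$ for $\zeta>0$. The two responses cancel when the edges are one wavelength $2\pi/\kappa$ apart. The height of the kink is then $24\pi a/\kappa^3$, and its shape is given by
\begin{equation}\label{Phi}
\Phi(s)=\frac{\pi+s+\sin s}{2\pi}\quad(|s|\le\pi),\qquad \Phi(s)=0\quad(s<-\pi),\qquad\Phi(s)=1\quad(s>\pi).
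\end{equation}

\begin{Theorem}\label{T1}
Let Assumption \ref{A} hold. There is a constant $C_0\ge8$, depending only on $M$, such that for every $h>0$ with
$$
b\ge C_0(1+h^2)
$$
the lattice (\ref{lattice}) has a travelling kink with $0<c<1$. The kink satisfies $\phi(-\zeta)=b-\phi(\zeta)$ and approaches its limits exponentially fast. With $\varepsilon=\big((1+h^2)/b\big)^{1/3}$,
\begin{align}
&1-c^2\asymp\min(1,h)\,\varepsilon^2,\label{speed}\\
&\Var\phi\le b+C(1+h^2),\label{var}\\
&\sup_{\zeta\in\R}\big|b^{-1}\phi(\zeta)-\Phi(\kappa\zeta)\big|\le C\varepsilon\log(1/\varepsilon).\label{shape}
\end{align}
\end{Theorem}

\begin{Theorem}\label{T2}
Let Assumption \ref{A} hold and let $h>0$. Every travelling kink has $c<1$ and
\begin{equation}\label{lower}
\Var\phi\ge C^{-1}(1+h^2)\max\left\{1,\left(\frac{\min(1,h)}{1-c^2}\right)^{3/2}\right\}.
\end{equation}
\end{Theorem}

The kinks of Theorem \ref{T1} have $\Var\phi\asymp b$. Up to constants, they are therefore the fastest kinks of their total variation, and they exist in the largest possible range of $h$.

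\begin{Theorem}\label{T3}
Let Assumption \ref{A} hold with $b>C_0$, and put $h_b=(b/C_0-1)^{1/2}$. There is a compact connected set on the plane $(c,h)$ that contains the point $(1,0)$ and meets the line $h=h_b$, such that each of its other points carries a kink with the properties listed in Theorem \ref{T1}.
\end{Theorem}

\begin{Corollary}\label{C1}
There is an absolute constant $C$ such that, for every $h>0$ and every integer $Q\ge C(1+h^2)$, the discrete sine--Gordon lattice has an exponentially localized travelling kink of charge $Q$.
\end{Corollary}

Theorem \ref{T1} also yields single kinks. The Peyrard--Remoissenet potentials \cite{PR82}, normalized by $W''(0)=1$, are
\begin{equation}\label{PR}
W(s)=\frac{2\tau^2}{1+\tau^2},\qquad \tau=\frac1\delta\tan\frac{\delta s}2,\qquad 0<\delta\le1 .
\end{equation}
The value $\delta=1$ gives $1-\cos s$, and adjacent wells are a distance $b=2\pi/\delta$ apart. Since $d\tau/ds=(1+\delta^2\tau^2)/2$, the derivatives $W'$ and $W''$ are bounded uniformly in $\delta$. Also $W(s)\ge s^2/4$ for $|s|\le1$. Hence $M$ does not depend on $\delta$.

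\begin{Corollary}\label{C2}
There is an absolute constant $C$ such that, for every $h>0$ and every $\delta\le C^{-1}(1+h^2)^{-1}$, the lattice with the potential (\ref{PR}) has an exponentially localized travelling kink between two adjacent wells.
\end{Corollary}

\section{Decomposition, index and first integral}

To treat all step sizes at once, we set
$$
\eta=\min(1,h^{1/2}),\qquad A=\max(1,h^2),\qquad x=\eta\zeta,\qquad \phi(\zeta)=Av(x),\qquad\kappa=\eta k .
$$
Then $A\eta^4=h^2$ and $A\asymp1+h^2$. At least one of $A$ and $\eta$ equals $1$. Equation (\ref{AD}) becomes
\begin{equation}\label{scaled}
Lv=g(v),\qquad Lv=\frac{v(x+\eta)-2v(x)+v(x-\eta)}{\eta^4}-\frac{c^2}{\eta^2}v''(x),
\end{equation}
where $g=V'$ and $V(v)=W(Av)/A$. Note that
$$
0\le V\le M,\qquad |g(v)|\le M\min(1,A|v|),\qquad V(v)\ge v^2/M\quad\text{if } |Av|\le1 .
$$
From now on, the letter $u$ without an index stands for $v'$.

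For $\mu>0$, let $L^2_\mu$ and $H^j_\mu$ consist of the functions $v$ with $e^{-\mu x}v$ in $L^2(\R)$ and $H^j(\R)$, respectively. Put $\|v\|_\mu=\|e^{-\mu x}v\|_{L^2}$. For $v\in H^1_\mu$ we have $v(-\infty)=0$ and
\begin{equation}\label{elem}
\|v\|_\mu\le\mu^{-1}\|u\|_\mu,\qquad |v(x)|\le\int_{-\infty}^x|u|\,ds\le(2\mu)^{-1/2}e^{\mu x}\|u\|_\mu .
\end{equation}
We use $\|v'\|_\mu$ as the Hilbert norm of $H^1_\mu$.

Let $0<k\le\mu<\min(\nu,\kappa_0,1/2)$. The symbol of $L$ is $\eta^{-4}D(\eta\lambda)$. By Lemma \ref{L-disp} it has no zeros on the line $\Re\lambda=\mu$, so $L:H^2_\mu\to L^2_\mu$ is an isomorphism. By (\ref{partial}), the solution of $Lv=f$ is
\begin{equation}\label{decomp}
v=\alpha y-\beta\eta^2y''+K_\eta*f,\qquad K_\eta(x)=\eta^3K(x/\eta),
\end{equation}
where $y\in H^4_\mu$ solves
\begin{equation}\label{yeq}
y^{({\rm iv})}+k^2y''=f,\qquad y(x)=\int_{-\infty}^x\frac{k(x-s)-\sin k(x-s)}{k^3}\,f(s)\,ds .
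\end{equation}
The $L^1$ norms of $K_\eta$ and $K'_\eta$ are at most $C$. Formulas (\ref{decomp})--(\ref{yeq}) are an exact version of the fourth-order reduction in \cite{IP06}, where the same constants $12$ and $2/5$ appear.

Near $x=-\infty$, the force $g(v)$ is close to $\omega v$, where $\omega=AW''(0)$. Let $\mathbf 1_-$ be the indicator function of $(-\infty,0)$.

\begin{Lemma}\label{L-index}
Let $\mu$ be small enough, depending only on $M$, and let $0<k\le\mu$. Then for every $h>0$ the operator
$$
\mathcal Tv=v-\omega L^{-1}(\mathbf 1_-v)
$$
is Fredholm of index $1$ on $H^1_\mu$. It depends continuously on $(h,k)$ in the operator norm.
\end{Lemma}

\begin{Proof}
The multiplier $\lambda\eta^4/D(\eta\lambda)$ on $\Re\lambda=\mu$ is continuous in all variables and tends to zero at infinity, locally uniformly in $(h,k)$. Hence $L^{-1}:L^2_\mu\to H^1_\mu$ is norm continuous in $(h,k)$, and so is $\mathcal T$.

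For bounded operators $P_1$ and $P_2$, the operators $1-P_1P_2$ and $1-P_2P_1$ are Fredholm simultaneously and have the same index. We may therefore replace $\mathcal T$ by $1-\omega\mathbf 1_-L^{-1}$, acting on those functions in $L^2_\mu$ that vanish for $x>0$. After conjugation with $e^{-\mu x}$ and reflection in $x$, this is a Wiener--Hopf operator
$$
\varphi(x)\mapsto\varphi(x)-\int_0^\infty J(x-s)\varphi(s)\,ds
$$
on $L^2(0,\infty)$. Here $J\in L^1(\R)$ by (\ref{decomp})--(\ref{yeq}), and the symbol is
$$
\sigma(\xi)=1-\int_\R J(x)e^{i\xi x}dx=\frac{D(\Lambda)-h^2W''(0)}{D(\Lambda)},\qquad\Lambda=\eta(\mu+i\xi).
$$
Krein's theorem \cite{K58} states that, if $\sigma$ has no real zeros, such an operator is Fredholm and its index is minus the winding number of $\sigma$.

As $\xi$ runs over $\R$, the argument of $D(\Lambda)$ increases by $4\pi$. Indeed, each of the four linear factors in Lemma \ref{L-disp}(a) contributes $\pi$. The factor $m$ contributes nothing, because it has no zeros in the strip, is positive on $i\R$, and behaves like $-c^2\Lambda^{-2}$ at infinity.

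Write $\Lambda=p+iq$ with $p=\eta\mu$. Then $\Im D=2(\sinh p\sin q-c^2pq)$. If $D(\Lambda)$ is real, then either $q=0$ or
$$
\frac{\sin q}q=\frac{c^2p}{\sinh p}=1-{\rm O}(p^2+\kappa^2).
$$
In both cases $|q|\le C\eta\mu$, and Lemma \ref{L-disp}(a) gives $|D(\Lambda)|\le C\eta^4\mu^4$ with an absolute constant $C$. On the other hand, $h^2W''(0)\ge2\eta^4/M$. So for small $\mu$ the curve $D(\Lambda)-h^2W''(0)$ avoids $[0,\infty)$, and its argument can be taken in $(0,2\pi)$. For large $|q|$ we have $\Re D\sim c^2q^2$ and $\Im D\sim-2c^2pq$. This argument therefore increases from $0$ to $2\pi$. The winding number of $\sigma$ is $-1$, and the index is $1$.
\end{Proof}

Equation (\ref{scaled}) has a first integral (see \cite{BS18} for conservation laws of this kind in nonlocal equations). Let $T=\{(s,t):s,t>0,\ s+t<1\}$ and define, for any $c>0$,
\begin{equation}\label{H}
H[u](x)=\frac1{\eta^2}\left(\iint_Tu(x-\eta s)\,u(x+\eta t)\,ds\,dt-\frac{c^2}2u(x)^2\right).
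\end{equation}
The double integral equals $\eta^{-2}\iint u(x_1)u(x_2)\,dx_1dx_2$ over the set $x_1<x<x_2<x_1+\eta$. Its derivative is $\eta^{-2}u(x)\big(\int_x^{x+\eta}u-\int_{x-\eta}^xu\big)$. Hence, for $v\in H^2_{\rm loc}$,
\begin{equation}\label{Hprime}
\frac d{dx}H[u]=u\,Lv .
\end{equation}
If $Lv=g(v)$ for $x<\ell$, and if $v$ and $u$ tend to zero at $-\infty$, it follows that
\begin{equation}\label{energy}
H[u](x)=V(v(x))\ge0\qquad\text{for }x\le\ell .
\end{equation}

We need two consequences of (\ref{energy}). The first says that a particle cannot leave its well unless its neighbour has moved a distance of order $h^2$.

\begin{Lemma}\label{L-barrier}
Let $v(-\infty)=0$ and let (\ref{energy}) hold. If $x_1\le\ell$ is the first point at which $|Av|=1$, then
$$
\int_{-\infty}^{x_1+1}|u|\,dx\ge\frac1{2M}.
$$
\end{Lemma}

\begin{Proof}
If $A=1$, the integral is at least $|v(x_1)|=1$. Otherwise $\eta=1$, and integration over $s$ in (\ref{H}) gives
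$$
\frac1{MA}\le V(v(x_1))\le\int_0^1u(x_1+t)\big(v(x_1)-v(x_1+t-1)\big)dt\le\frac2A\int_{x_1}^{x_1+1}|u|\,dx .
$$
\end{Proof}

The second says that the part of a solution that stays in the well is controlled by the remaining part. It is proved in Appendix A.

\begin{Lemma}\label{L-weight}
Let $\mu$ be small enough, depending only on $M$, and let $0<k\le\mu$. Let $\rho$ be a positive $C^2$ function with $|\rho'|\le2\mu\rho$ and $|\rho''|\le4\mu^2\rho$. Suppose that $v\in H^2_{\rm loc}$ satisfies (\ref{energy}) with some $\ell\le\infty$, that $\int_\R\rho u^2dx<\infty$, and that $|Av|\le1$ on $(-\infty,x_0]$ for some finite $x_0\le\ell$. Then
$$
\int_\R\rho u^2dx\le C\int_{x_0}^\infty\rho v^2dx+C\int_\ell^\infty\rho\,|H[u]|\,dx,
$$
where $C$ depends only on $M$.
\end{Lemma}

We now fix $\mu=\mu(M)$ so that Lemmas \ref{L-index} and \ref{L-weight} hold.

\section{A priori analysis of fronts}

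Only part (i) of Assumption \ref{A} is used in this section. Let $0<k\le\mu$, and let $\ell$ satisfy
\begin{equation}\label{theta}
\frac\pi2\le k\ell\le\frac{3\pi}2 .
\end{equation}
We call $v\in H^2_\mu$ a \emph{front} if the functions $u=v'$ and $f=Lv$ satisfy
\begin{equation}\label{front}
\|u\|_\mu=1,\qquad f=g(v)\ \text{ on }(-\infty,\ell),\qquad|f|\le M\ \text{ on }\R .
\end{equation}
The first condition excludes $v=0$ and fixes the position of the edge. Every front satisfies (\ref{energy}). The next result shows that all fronts follow the formal picture of Section 2, with a nonzero impulse $a$.

\begin{Proposition}\label{P}
There is $k_0=k_0(M)\in(0,\mu]$ with the following property. For every $h>0$, every $k\le k_0$ and every front $v$, there is a real number $a$ with $C^{-1}\le|a|\le C$ such that, for $0\le x\le\ell$,
\begin{align}
y''(x)&=a\,\frac{\sin kx}k+{\rm O}\big(\log(2+x)\big),\label{P1}\\
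y(x)&=a\,\frac{kx-\sin kx}{k^3}+{\rm O}\big((1+x)^2\log(2+x)\big),\label{P2}\\
v(x)&=\alpha y(x)+{\rm O}(1+x).\label{P3}
\end{align}
Here $y$ is given by (\ref{yeq}). Moreover,
\begin{equation}\label{P4}
|y(\ell)|\asymp|v(\ell)|\asymp k^{-3},\qquad\int_{-\infty}^\ell|u|\,dx\le|v(\ell)|+C .
\end{equation}
\end{Proposition}

\begin{Proof}
The numbers $R_1,R_2,\dots$ below depend only on $M$. We decrease $k_0$ finitely many times; in particular, $\ell$ exceeds each $R_j$.

\medskip\noindent\emph{Step 1: upper bounds.}
Put $I(x)=\int_{-\infty}^xf\,ds$ and $w=y'$. Then $w''+k^2w=I$, and
\begin{equation}\label{duhamel}
\big(y,\ w,\ w'\big)(x)=\int_{-\infty}^x\left(\frac{1-\cos k(x-s)}{k^2},\ \frac{\sin k(x-s)}k,\ \cos k(x-s)\right)I(s)\,ds .
\end{equation}
We claim that $\|I\|_\mu\le C$. If $A=1$, then $|f|\le M|v|$ for $x<0$ and $|f|\le M$ for $x>0$. Hence $\|f\|_\mu\le C$, and the claim follows from (\ref{elem}). If $\eta=1$, then $I=\Gamma*u-c^2u$ with $\Gamma(x)=\max(1-|x|,0)$, and the claim is immediate.

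It follows that $\int_{-\infty}^0(1+s^2)|I|\,ds\le C$. Since $|I'|\le M$, it also follows that $|I(0)|\le C$. Thus, for $x\ge0$,
\begin{equation}\label{crude}
|I|\le C(1+x),\qquad|w'|\le C(1+x)^2,\qquad|w|\le C(1+x)^3 .
\end{equation}
Differentiating (\ref{decomp}), we get $u=\alpha_1w-\beta\eta^2I+K_\eta'*f$. Therefore
\begin{equation}\label{uw}
|u-\alpha_1w|\le C(1+|I|).
\end{equation}
In particular, $|u|\le C(1+x)^3$ for $x\ge0$. By (\ref{elem}), (\ref{Hprime}) and $0\le H[u](0)\le M$,
\begin{equation}\label{crude2}
|v|+|H[u]|\le C(1+x)^4\qquad\text{for }x\ge0 .
\end{equation}

\medskip\noindent\emph{Step 2: the front is not small near the origin.}
By Lemma \ref{L-barrier} and (\ref{elem}), there is $R_1>0$ such that $|Av|\le1$ on $(-\infty,-R_1]$. Lemma \ref{L-weight} with $\rho=e^{-2\mu x}$ gives
$$
1\le C\int_{-R_1}^\infty e^{-2\mu x}v^2dx+C\int_\ell^\infty e^{-2\mu x}|H[u]|\,dx .
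$$
By (\ref{crude2}), there is $R_2$ such that the region $x>R_2$ contributes at most $1/2$ to the right-hand side. So $|v|\ge C^{-1}$ at some point of $[-R_1,R_2]$, and $\int_{-\infty}^{R_2}|u|\,dx\ge C^{-1}$. Define
$$
\bar u(x)=\left(\int_{x-1}^xu^2ds\right)^{1/2}.
$$
This function is continuous, and $\bar u(x)\le e^{\mu x}$. Because of this decay at $-\infty$, there is a point $x_*$ with
\begin{equation}\label{xstar}
|x_*|\le C,\qquad\bar u(x_*)\ge C^{-1}.
\end{equation}

\medskip\noindent\emph{Step 3: a maximum principle.}
We integrate the inequality (\ref{energy}) over $(x-1,x)$ and apply the Cauchy--Schwarz inequality for each $(s,t)\in T$. This yields
\begin{equation}\label{sub}
H[\bar u](x)\ge0\qquad\text{for }x\le\ell .
\end{equation}
Consider the comparison function
$$
\Psi(x)=\frac{1-\cos kx}{k^2}-1 .
$$
Its primitive is a combination of $x$ and $\sin kx$, both of which are annihilated by $L$. By (\ref{Hprime}), $H[\Psi]$ is constant. We evaluate it at $x=0$. For $|x|\le1$ we have $x^2/3\le\Psi(x)+1\le x^2/2$, so $\Psi(-\eta s)\Psi(\eta t)\le1-\eta^2s^2/3$ on $T$. Since $\iint_Ts^2\,ds\,dt=1/12$, $1-c^2\le\eta^2k^2/12$ and $k\le1/2$,
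\begin{equation}\label{super}
H[\Psi]\le\frac{1-c^2}{2\eta^2}-\frac1{36}\le\frac{k^2}{24}-\frac1{36}<0 .
\end{equation}
Also, as $(1-\cos z)/z^2$ decreases on $(0,2\pi)$,
\begin{equation}\label{Psi}
x^2/200\le\Psi(x)\le x^2\qquad\text{for }20\le x\le7\pi/(4k).
\end{equation}

Let $R_3\ge|x_*|+2$, and let $k_0(R_3+20)\le\pi/4$. For $X\in[R_3,\ell]$, put
$$
q(x)=\frac{\bar u(x)}{\Psi(x+R_3+20)},\qquad q_{\max}=\max_{[-R_3,X]}q .
$$
By (\ref{theta}), the bounds (\ref{Psi}) apply to the denominator on $[-R_3,X]$. By (\ref{xstar}),
$$
q_{\max}\ge C^{-1}(2R_3+20)^{-2},
$$
where $C$ does not depend on $R_3$. On $[-R_3,1-R_3]$ we have $q\le e^{\mu(1-R_3)}$. We fix $R_3$ so large that the maximum is not attained on this interval.

Suppose that the maximum is attained at a point $x\in[1-R_3,X-1]$. Then $0\le\bar u\le q_{\max}\Psi(\cdot+R_3+20)$ on $[x-\eta,x+\eta]$, with equality at $x$. The definition (\ref{H}) gives $H[\bar u](x)\le q_{\max}^2H[\Psi]$, which contradicts (\ref{sub}) and (\ref{super}). The maximum is therefore attained on $[X-1,X]$, and (\ref{Psi}) implies
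\begin{equation}\label{growth}
\max_{[X-2,X]}|u|\ge C^{-1}X^2\qquad\text{for }R_3\le X\le\ell .
\end{equation}

\medskip\noindent\emph{Step 4: a pointwise lower bound.}
On $[0,\ell]$ we have $uf=\frac d{dx}V(v)$, so (\ref{uw}) gives
\begin{equation}\label{wf}
\alpha_1wf=\frac d{dx}V(v)+{\rm O}(1+|I|).
\end{equation}
The function $B=wI-\frac12(w')^2-\frac12k^2w^2$ satisfies $B'=wf$ and $|B(0)|\le C$. Integrating (\ref{wf}) and using (\ref{crude}) and $0\le V\le M$, we find $|B|\le C(1+x)^2$. Therefore
$$
(w')^2\le2|w||I|+2|B|\le C(1+x)(|w|+1+x)\qquad\text{on }[0,\ell].
$$
On $[X-2,X]$, the function $(|w|+X)^{1/2}$ thus has Lipschitz constant at most $CX^{1/2}$. By (\ref{growth}), (\ref{uw}) and (\ref{crude}), it is at least $C^{-1}X$ at some point of this interval, provided $X$ is large. Hence there is $R_4\ge R_3$ such that
\begin{equation}\label{wlow}
|w(x)|\ge C^{-1}x^2\qquad\text{for }R_4\le x\le\ell .
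\end{equation}

\medskip\noindent\emph{Step 5: convergence of the impulse.}
On $[R_4,\ell]$, put $\tilde I=I-V(v)/(\alpha_1w)$, so that $\tilde I=I+{\rm O}(x^{-2})$. By (\ref{wf}), (\ref{crude}) and (\ref{wlow}),
$$
|\tilde I'|\le C\,\frac{1+|I|}{|w|}+C\,\frac{|w'|}{w^2}\le C\,\frac{1+|\tilde I|}{x^2}.
$$
Gronwall's inequality gives $|\tilde I|\le C$. With $a=\tilde I(\ell)$, we obtain $|a|\le C$ and
$$
|I(x)-a|\le\frac C{1+x}\qquad\text{for }0\le x\le\ell .
$$
Inserting this in (\ref{duhamel}) gives (\ref{P1}), (\ref{P2}) and
\begin{equation}\label{wasym}
w(x)=a\,\frac{1-\cos kx}{k^2}+{\rm O}\big((1+x)\log(2+x)\big).
\end{equation}
Comparing (\ref{wasym}) with (\ref{wlow}) at $x=\ell$ shows that $|a|\ge C^{-1}$ if $k_0$ is small.

Formula (\ref{P3}) follows from (\ref{decomp}) and (\ref{P1}). The first part of (\ref{P4}) follows from (\ref{P2}), (\ref{P3}) and (\ref{theta}). Finally, (\ref{wasym}) and (\ref{uw}) show that $u$ has the sign of $a$ on some interval $[R_5,\ell]$. Together with (\ref{elem}), this gives the second part of (\ref{P4}).
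\end{Proof}

\section{Existence of travelling kinks and their branches}

We need a theorem of Borsuk--Ulam type with two additional parameters. It is proved in Appendix B.

\begin{Lemma}\label{L-top}
Let $E$ be a real Hilbert space with unit sphere $S_E$, and let $P=[0,1]^2$. Let $\mathcal T_p$, $p\in P$, be a norm continuous family of Fredholm operators of index $1$ on $E$. Let $\mathcal K:S_E\times P\times[0,1]\to E$ be continuous with relatively compact image, and let $G_0,G_1,G_2$ be continuous real functions on the same domain. Put
$$
Z=\{(v,p,t):\ \mathcal T_pv=\mathcal K(v,p,t)\}.
$$
Assume the following.
\begin{itemize}
\item[(a)] At $t=0$, the maps $\mathcal K$ and $G_0$ are odd in $v$, and $G_1$ and $G_2$ are even in $v$.
\item[(b)] On $Z$ we have $G_0\ne0$ and, for $j=1,2$, $G_j<0$ where $p_j=0$ and $G_j>0$ where $p_j=1$.
\end{itemize}
Then $Z$ is compact, and it contains a point with $t=1$, $G_0>0$ and $G_1=G_2=0$.
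\end{Lemma}

\begin{Proof}[Proof of Theorem \ref{T1}]
\emph{Step 1: an auxiliary problem.}
For $0\le t\le1$, let
$$
W_t(s)=tW(s)+\frac{1-t}2\big(W(s)+W(-s)\big),\qquad g_t(v)=W_t'(Av).
$$
Each $W_t$ satisfies Assumption \ref{A}(i) with the same $M$, and $W_t''(0)=W''(0)$. The potential $W_0$ is even, and $W_1=W$. For $v\in H^1_\mu$, we extend the force from $x<\ell$ by odd reflection:
$$
\mathcal N(v)(x)=\begin{cases}g_t(v(x)),&x<\ell,\\-g_t(v(2\ell-x)),&x>\ell.\end{cases}
$$
On the unit sphere of $E=H^1_\mu$, we consider the equation $v=L^{-1}\mathcal N(v)$. It can be written as
\begin{equation}\label{fixed}
\mathcal Tv=\mathcal K(v):=L^{-1}\big(\mathcal N(v)-\omega\mathbf 1_-v\big).
\end{equation}
Every solution is a front for the potential $W_t$.

The map $\mathcal K$ is continuous and compact when $(h,k,\ell,t)$ ranges over a compact set. To see this, take a sequence $v_n$ on the unit sphere and a convergent sequence of parameters. A subsequence of $v_n$ converges weakly and locally uniformly. The functions $\mathcal N(v_n)-\omega\mathbf 1_-v_n$ then converge almost everywhere, and they are uniformly bounded on each half-line $x>-R$. For $x<-R$ they are bounded by $o(1)|v_n|$ as $R\to\infty$, uniformly in $n$, by (\ref{elem}) and the continuity of $W''$. They therefore converge in $L^2_\mu$. The same argument shows that $\mathcal N$ is continuous with values in $L^2_\mu$.

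\medskip\noindent\emph{Step 2: the degree argument.}
Define $y$ by (\ref{yeq}) with $f=\mathcal N(v)$, and put
$$
G_0=y(\ell),\qquad G_1=-y(\ell)\,y''(\ell),\qquad G_2=b-2A\alpha|y(\ell)| .
$$
These functions are continuous in $v$ and in the parameters. Condition (a) of Lemma \ref{L-top} holds because $g_0$ is odd.

By (\ref{P4}), there is $C_1=C_1(M)\ge1$ such that all fronts with $k\le k_0$ satisfy
\begin{equation}\label{C1bound}
C_1^{-1}k^{-3}\le2\alpha|y(\ell)|\le C_1k^{-3}.
\end{equation}
In particular, $G_0\ne0$ on solutions of (\ref{fixed}). By (\ref{P1}) and (\ref{P2}), with $\theta=k\ell$,
$$
k^4G_1=-a^2(\theta-\sin\theta)\sin\theta+{\rm O}\big(k\log(1/k)\big).
$$
After decreasing $k_0$, we have $G_1<0$ at $\theta=\pi/2$ and $G_1>0$ at $\theta=3\pi/2$ on all solutions. Now set
$$
k_-(h)=\left(\frac A{2C_1b}\right)^{1/3},\qquad k_+(h)=\left(\frac{2C_1A}b\right)^{1/3},\qquad C_0=\frac{2C_1}{k_0^3}.
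$$
The hypothesis $b\ge C_0(1+h^2)$ gives $k_+\le k_0$. By (\ref{C1bound}), solutions have $G_2\le-b$ at $k=k_-$ and $G_2\ge b/2$ at $k=k_+$.

We apply Lemma \ref{L-top} with $\theta=\pi/2+\pi p_1$ and $k=k_-+(k_+-k_-)p_2$. The hypothesis on $\mathcal T$ is Lemma \ref{L-index}. We obtain $k\in[k_-,k_+]$, a number $\ell$ satisfying (\ref{theta}), and a solution $v$ of (\ref{fixed}) with $t=1$ such that
\begin{equation}\label{match}
y''(\ell)=0,\qquad2A\alpha\,y(\ell)=b .
\end{equation}

\medskip\noindent\emph{Step 3: the solution is a kink.}
The function $f=\mathcal N(v)$ is odd about $\ell$. Hence $Y(x)=y(x)+y(2\ell-x)$ solves $Y^{({\rm iv})}+k^2Y''=0$. It has $Y'(\ell)=Y'''(\ell)=0$ by symmetry, and $Y''(\ell)=0$ by (\ref{match}). So $Y\equiv2y(\ell)$. Since $K_\eta$ is even, $K_\eta*f$ is odd about $\ell$. Then (\ref{decomp}) and (\ref{match}) give
$$
Av(x)+Av(2\ell-x)=b\qquad\text{for all }x\in\R .
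$$
For $x>\ell$, Assumption \ref{A}(ii) now yields
$$
f(x)=-W'\big(b-Av(x)\big)=W'\big(Av(x)\big)=g(v(x)).
$$
Thus $Lv=g(v)$ on all of $\R$, and $v\in C^2(\R)$. The function $\phi(\zeta)=Av(\ell+\eta\zeta)$ solves (\ref{AD}) and satisfies $\phi(-\zeta)=b-\phi(\zeta)$. By (\ref{elem}), it tends exponentially fast to $0$ at $-\infty$, and hence to $b$ at $+\infty$.

\medskip\noindent\emph{Step 4: estimates.}
We have $k\asymp\varepsilon$ and $1-c^2=\eta^2k^2/\alpha$, which is (\ref{speed}). The bound (\ref{var}) follows from (\ref{P4}) and the symmetry of $\phi$.

Let $r=k\log(1/k)$. By (\ref{P1}) and (\ref{match}), $\theta=\pi+{\rm O}(r)$. By (\ref{P2}), (\ref{P3}) and $Ak^{-3}\asymp b$,
$$
Av(x)=\frac{A\alpha a}{k^3}(kx-\sin kx)+{\rm O}(br)\qquad\text{for }0\le x\le\ell .
$$
Taking $x=\ell$ shows that $A\alpha a/k^3=b/(2\pi)+{\rm O}(br)$. For $x\le0$ we have $|Av|\le CA={\rm O}(br)$. Hence $Av(x)=b\,\Phi(kx-\pi)+{\rm O}(br)$ for all $x\le\ell$. Since $kx=\theta+\kappa\zeta$ and $\Phi$ is Lipschitz, (\ref{shape}) holds for $\zeta\le0$. By symmetry it holds for all $\zeta$.
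\end{Proof}

\begin{Proof}[Proof of Theorem \ref{T2}]
Let $v$ be the rescaled kink. By (\ref{scaled}), $v''$ is bounded. Since $v$ has limits at $\pm\infty$, its derivative $u$ tends to zero there, and (\ref{energy}) holds on $\R$. Let $x$ be the last point at which $|u|$ attains its maximum. Then
$$
c^2u(x)^2\le2\iint_T|u(x-\eta s)|\,|u(x+\eta t)|\,ds\,dt<u(x)^2,
$$
so $c<1$. As $b>1$, Lemma \ref{L-barrier} gives $\Var\phi\ge A/(2M)$. This proves (\ref{lower}) when $1-c^2\ge\eta^2k_0^2/13$.

In the remaining case $k\le k_0$. We may assume that $\Var\phi<\infty$, so that $u\in L^2(\R)$. Choose $x_0$ with $|Av|\le1$ on $(-\infty,x_0]$. The weights $\rho=(\delta+e^{2\mu x})^{-1}$, $\delta>0$, are admissible in Lemma \ref{L-weight}. With $\ell=\infty$, that lemma gives
$$
\int_\R\frac{u^2\,dx}{\delta+e^{2\mu x}}\le C\int_{x_0}^\infty e^{-2\mu x}v^2dx<\infty .
$$
Letting $\delta\to0$, we find $u\in L^2_\mu$. It follows that $v\in H^1_\mu$, and then $v\in H^2_\mu$ by (\ref{scaled}). After a translation, $\|u\|_\mu=1$, so $v$ is a front with $\ell=\pi/k$. By (\ref{P4}),
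$$
\Var\phi\ge A|v(\ell)|\ge C^{-1}Ak^{-3}.
$$
Since $k^2=\alpha(1-c^2)/\min(1,h)$, this gives (\ref{lower}).
\end{Proof}

\begin{Remark}
The first integral also gives an explicit obstruction to monotonic kinks, which requires no bounds on $W$. In the original variables, a monotonic kink satisfies
$$
h^2W(\phi(\zeta))\le\iint_T\phi'(\zeta-s)\phi'(\zeta+t)\,ds\,dt\le\phi(\zeta)\big(b-\phi(\zeta)\big).
$$
Evaluate this where $\phi=b/2$. It follows that, at any speed, there is no monotonic single kink in the sine--Gordon lattice for $h>\pi/\sqrt2$, and none in the $\phi^4$ lattice $W(s)=s^2(2-s)^2/4$ for $h>2$.
\end{Remark}

\begin{Proof}[Proof of Theorem \ref{T3}]
For $0<h_1<h_b$, the set
$$
\Omega=\{(h,k):\ h_1\le h\le h_b,\ k_-(h)\le k\le k_+(h)\}
$$
is a topological rectangle. Let $\Sigma\subset\Omega$ consist of the points for which (\ref{fixed}) with $t=1$ and (\ref{match}) have a solution with some $\ell$ satisfying (\ref{theta}). The set $\Sigma$ is compact, because $\mathcal K$ is compact and $\mathcal T$ is a continuous family of Fredholm operators. By Steps 3 and 4 above, each point of $\Sigma$ carries a kink with the properties of Theorem \ref{T1}.

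In Step 2, we may let $p_2$ parameterize any path in $\Omega$ from the side $k=k_-$ to the side $k=k_+$. So $\Sigma$ meets every such path. A compact subset of a rectangle that meets every path between two opposite sides contains a compact connected set joining the other two sides. We map this set to the plane $(c,h)$ by (\ref{kappa}), and take a Hausdorff limit along a sequence $h_1\to0$. The limit is compact and connected, and it meets the lines $h=0$ and $h=h_b$. By (\ref{speed}), its only point with $h=0$ is $(1,0)$. Its other points carry kinks, by the compactness of $\Sigma$ for each $h_1$.
\end{Proof}

\section{Conclusion}

Exact travelling kinks exist in the Frenkel--Kontorova lattice at every coupling. A step size $h$ forces the total variation of a kink to be at least of order $1+h^2$, and every charge above a fixed multiple of $1+h^2$ is realized. The mechanism is insensitive to the details of the substrate. For this reason it also gives single kinks whenever symmetric wells are far apart compared with their width.

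Several questions are not settled here. We have not computed $C_0$, so Corollary \ref{C1} does not cover a particular small charge, such as the double kinks observed in \cite{PK84} for $h$ near $1$. The degree argument gives neither uniqueness nor stability, and the kinks need not be monotonic near their edges. The bound (\ref{lower}) concerns the total variation, and it does not exclude strongly non-monotonic kinks of small charge at large $h$. Finally, Theorem \ref{T2} and Remark 1 exclude monotonic single sine--Gordon kinks only when $c$ is close to $1$ or $h$ is large. The computations in \cite{ACR03,IP06} suggest that there are none at all.

\appendix

\section{Proof of the weighted estimate}

We prove Lemma \ref{L-weight}. Write $\|u\|_\rho^2=\int_\R\rho u^2dx$, and define
$$
N(x)=\frac1{\eta^2}\iint_T\big(u(x+\eta t)-u(x-\eta s)\big)^2ds\,dt .
$$
Expanding the square in $N$, we find
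$$
2H[u]+N=\frac1{\eta^2}\left(\int_{-1}^1(1-|s|)\,u(x+\eta s)^2ds-c^2u(x)^2\right).
$$
We multiply by $\rho$, integrate, and move the average onto $\rho$. Since $\mu\le1/2$, we have $\rho(x+z)\le e^{|z|}\rho(x)$. Taylor's formula gives
$$
\int_{-1}^1(1-|s|)\rho(x+\eta s)\,ds-\rho(x)\le\frac{\eta^2}{12}\,4e\mu^2\rho(x).
$$
Also $1-c^2\le\eta^2\mu^2/12$. Therefore
\begin{equation}\label{virial}
\int_\R\rho\,\big(2H[u]+N\big)\,dx\le2\mu^2\|u\|_\rho^2 .
\end{equation}

Next we show that, with an absolute constant $C_*$,
\begin{equation}\label{poincare}
\|u\|_\rho^2\le C_*\left(\int_\R\rho N\,dx+\|v\|_\rho^2\right).
\end{equation}
Put $d(z)=\|u(\cdot+z)-u\|_\rho$. Translation by $z$ changes the norm $\|\cdot\|_\rho$ by a factor of at most $e^{|z|/2}$. Hence
$$
\int_\R\rho N\,dx\ge\frac1{e\eta^2}\int_0^1\tau\,d(\eta\tau)^2d\tau .
$$
Choose an integer $n$ with $1\le n\eta\le2$. By the triangle inequality, $d(n\eta\tau)\le e\,n\,d(\eta\tau)$ for $0\le\tau\le1$. So $\int_{1/2}^1d(n\eta\tau)^2d\tau$ is bounded by an absolute multiple of $\int\rho N\,dx$. Now (\ref{poincare}) follows from the identity
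$$
u(x)=2\int_{1/2}^1\big(u(x)-u(x+n\eta\tau)\big)d\tau+\frac2{n\eta}\Big(v(x+n\eta)-v\big(x+\tfrac12n\eta\big)\Big).
$$

On $(-\infty,x_0]$ we have $v^2\le MV(v)=MH[u]$, and on $[x_0,\ell)$ we have $H[u]\ge0$. Combining (\ref{poincare}) with (\ref{virial}), we obtain
\begin{align*}
\|u\|_\rho^2&\le C_*M\left(\int_\R\rho N\,dx+2\int_{-\infty}^\ell\rho H[u]\,dx\right)+C_*\int_{x_0}^\infty\rho v^2dx\\
&\le2C_*M\mu^2\|u\|_\rho^2+2C_*M\int_\ell^\infty\rho\,|H[u]|\,dx+C_*\int_{x_0}^\infty\rho v^2dx .
\end{align*}
The lemma follows if $4C_*M\mu^2\le1$.

\section{Proof of the topological lemma}

We prove Lemma \ref{L-top}. It combines the classical arguments for the Borsuk--Ulam and Poincar\'e--Miranda theorems, and it uses the degree and the intersection number modulo two \cite[Chapter 5]{H76}.

Suppose that $\mathcal T_{p_n}v_n-\mathcal K(v_n,p_n,t_n)\to0$. Along a subsequence, $(p_n,t_n)\to(p,t)$ and $\mathcal K(v_n,p_n,t_n)$ converges. Then $\mathcal T_pv_n$ converges. Since $\mathcal T_p$ is Fredholm and $v_n$ is bounded, a further subsequence of $v_n$ converges. Thus $Z$ is compact, and for all small $\delta>0$ condition (b) remains true on the set
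$$
Z_\delta=\{(v,p,t):\ \|\mathcal T_pv-\mathcal K(v,p,t)\|\le\delta\}.
$$

Fix such a $\delta$. Choose a subspace $E_0\subset E$ of finite dimension $n\ge1$, with orthogonal projection $\Pi$, such that $\|(1-\Pi)\mathcal K\|\le\delta$ everywhere and $\operatorname{Ran}\mathcal T_p+E_0=E$ for all $p\in P$. The second requirement can be met because it is open in $p$ and $P$ is compact. The kernels $E_p$ of the surjections $(1-\Pi)\mathcal T_p:E\to E_0^\perp$ have dimension $n+1$ and form a vector bundle over $P$. This bundle is trivial. A continuous orthonormal frame identifies the unit sphere of each $E_p$ with $S^n$, and the identification commutes with $v\mapsto-v$.

On $S^n\times P\times[0,1]$, the map $F=\mathcal T_pv-\Pi\mathcal K$ takes values in $E_0\cong\R^n$, and its zeros lie in $Z_\delta$. Consider
$$
\mathcal F_t=(F,G_1,G_2)(\cdot,\cdot,t):\ S^n\times P\to\R^{n+2}.
$$
By (b), $\mathcal F_t$ has no zeros on $S^n\times\partial P$ and none where $G_0=0$. Hence its degree modulo two on the open set $\{G_0(\cdot,\cdot,t)>0\}\cap(S^n\times\operatorname{int}P)$ is defined and does not depend on $t$.

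At $t=0$, condition (a) shows that $\mathcal F_0$ is a section of a vector bundle of rank $n+2$ over $\R\mathrm P^n\times P$. This bundle is the sum of $n$ copies of the tautological line bundle and a trivial plane bundle. In each antipodal pair of zeros of $\mathcal F_0$, exactly one has $G_0>0$. The degree above therefore equals the intersection number modulo two of this section with the zero section.

We deform $G_j$ linearly into $p_j-1/2$ for $j=1,2$. We then deform $F$ linearly into the map that takes a point of $S^n\subset\R^{n+1}$ to its first $n$ coordinates. Both deformations preserve the symmetry. Neither creates zeros on the boundary, by (b) in the first case and because $p_j-1/2\ne0$ on the faces $p_j=0,1$ in the second. The final section has exactly one zero, and it is transversal. So the degree equals one.

It follows that $Z_\delta$ contains a point with $t=1$, $G_0>0$ and $G_1=G_2=0$. As $\delta\to0$, a subsequence of these points converges to a point of $Z$ with $t=1$, $G_0\ge0$ and $G_1=G_2=0$. By (b), $G_0>0$ at this point.

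\begin{thebibliography}{99}

\bibitem{ACR03} A.A. Aigner, A.R. Champneys and V.M. Rothos, A new barrier to the existence of moving kinks in Frenkel--Kontorova lattices, Physica D {\bf 186} (2003), 148--170.

\bibitem{AMP14} G.L. Alfimov, E.V. Medvedeva and D.E. Pelinovsky, Wave systems with an infinite number of localized traveling waves, Phys. Rev. Lett. {\bf 112} (2014), 054103.

\bibitem{BS18} B. Bakker and A. Scheel, Spatial Hamiltonian identities for nonlocally coupled systems, Forum Math. Sigma {\bf 6} (2018), e22.

\bibitem{BSZ17} B. Buffoni, H. Schwetlick and J. Zimmer, Travelling waves for a Frenkel--Kontorova chain, J. Differential Equations {\bf 263} (2017), 2317--2342.

\bibitem{BSZ18} B. Buffoni, H. Schwetlick and J. Zimmer, Travelling heteroclinic waves in a Frenkel--Kontorova chain with anharmonic on-site potential, arXiv:1607.08534.

\bibitem{CK00} A.R. Champneys and Yu.S. Kivshar, Origin of multikinks in dispersive nonlinear systems, Phys. Rev. E {\bf 61} (2000), 2551--2554.

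\bibitem{FZK99} S. Flach, Y. Zolotaryuk and K. Kladko, Moving lattice kinks and pulses: an inverse method, Phys. Rev. E {\bf 59} (1999), 6105--6115.

\bibitem{FK38} Ya. Frenkel and T. Kontorova, On the theory of plastic deformation and twinning, Phys. Z. Sowjetunion {\bf 13} (1938), 1--10.

\bibitem{H76} M.W. Hirsch, {\em Differential Topology}, Springer, New York, 1976.

\bibitem{IK00} G. Iooss and K. Kirchg\"assner, Travelling waves in a chain of coupled nonlinear oscillators, Comm. Math. Phys. {\bf 211} (2000), 439--464.

\bibitem{IP06} G. Iooss and D.E. Pelinovsky, Normal form for travelling kinks in discrete Klein--Gordon lattices, Physica D {\bf 216} (2006), 327--345.

\bibitem{IJM13} S. Issa, M. Jazar and R. Monneau, Existence of supersonic traveling waves for the Frenkel--Kontorova model, Differential Integral Equations {\bf 26} (2013).

\bibitem{K58} M.G. Krein, Integral equations on a half-line with kernel depending upon the difference of the arguments, Uspekhi Mat. Nauk {\bf 13} (1958), no. 5, 3--120.

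\bibitem{KZ11} C.-F. Kreiner and J. Zimmer, Existence of subsonic heteroclinic waves for the Frenkel--Kontorova model with piecewise quadratic on-site potential, Nonlinearity {\bf 24} (2011), 1137--1163.

\bibitem{OPB06} O.F. Oxtoby, D.E. Pelinovsky and I.V. Barashenkov, Travelling kinks in discrete $\phi^4$ models, Nonlinearity {\bf 19} (2006), 217--235.

\bibitem{PK84} M. Peyrard and M.D. Kruskal, Kink dynamics in the highly discrete sine-Gordon system, Physica D {\bf 14} (1984), 88--102.

\bibitem{PR82} M. Peyrard and M. Remoissenet, Solitonlike excitations in a one-dimensional atomic chain with a nonlinear deformable substrate potential, Phys. Rev. B {\bf 26} (1982), 2886--2899.

\bibitem{SZE00} A.V. Savin, Y. Zolotaryuk and J.C. Eilbeck, Moving kinks and nanopterons in the nonlinear Klein--Gordon lattice, Physica D {\bf 138} (2000), 267--281.

\bibitem{S19} C. Sourdis, Traveling kinks in an infinite array of weakly coupled pendula, arXiv:1906.00527.

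\end{thebibliography}

\end{document}
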